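\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\oc}{\mathcal O}
\newcommand{\ac}{\mathcal A}
\newcommand{\vc}{\mathcal V}
\newcommand{\kc}{\mathcal K}
\newcommand{\HS}{\mathcal T_2}
\newcommand{\w}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\LP}{\mathrm P}
\newcommand{\sA}{\mathsf A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dip}{dip}
\DeclareMathOperator{\sign}{sign}

\title{Martingale solutions of the stochastic Navier--Stokes equations in arbitrary domains, and non-existence of strong Leray--Hopf solutions in 3D}
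\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stochastic Navier--Stokes equations are studied in an arbitrary open subset of $\R^d$. A martingale solution is constructed for gradient-dependent noise without Lipschitz continuity and under a weakened growth condition. It is then shown that for $d=3$ the probabilistically weak character of this result cannot be removed. For every open set and every non-zero, sufficiently regular additive noise, there is a deterministic force in $L^1_tL^2_x\cap L^2_tH^{-1}_x$ for which Leray--Hopf martingale solutions starting from rest exist, but none is adapted to the driving Wiener process.
\end{abstract}

\section{Introduction.}

Fix a non-empty open set $\oc\subset\R^d$, $d\ge2$, with no condition on its size or boundary. A viscous fluid in $\oc$, driven by a deterministic force $f$ and a cylindrical Wiener process $W$, obeys
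\[
du+\bigl(u\cdot\nabla u-\Delta u+\nabla p\bigr)\,dt=f\,dt+G(u)\,dW,\qquad \dv u=0,\qquad u|_{\partial\oc}=0 .
\]
In the notation of Section \ref{S:setting} this becomes
\begin{equation}\label{NS}
du+\ac u\,dt+B(u)\,dt=f\,dt+G(u)\,dW,\quad t\in[0,T],\qquad u(0)=u_0 .
\end{equation}

Brze\'zniak and Motyl \cite[Theorem 5.1]{BM} proved that \eqref{NS} has a martingale solution if $d\in\{2,3\}$, $\partial\oc$ is smooth, and $G$ is Lipschitz on $V$, coercive, locally continuous, and of linear growth from $H$ to $\HS(Y,V')$. Our first result, Theorem \ref{T:exist}, removes the restrictions on $d$ and $\partial\oc$ and the Lipschitz condition, and relaxes the last two hypotheses. For additive noise it also gives the energy inequality. Its proof is a variant of the usual compactness method.

The natural further improvement would be a solution on the \emph{given} stochastic basis. For $d=2$ and a small Lipschitz constant this is obtained in \cite[Section 7]{BM}. Our main result, Theorem \ref{T:main}, shows that for $d=3$ it is false in the Leray--Hopf class:
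\begin{quote}
\emph{For every open $\oc\subset\R^3$ and every non-zero additive noise $G\in\HS(Y,D(\ac))$ there is a deterministic $f\in L^1(0,T;L^2)\cap L^2(0,T;V')$ such that \eqref{NS} with $u_0=0$ has no probabilistically strong Leray--Hopf solution on any interval $[0,\tau]$.}
\end{quote}
The noise may be a single Brownian motion times a smooth field. For smooth $\partial\oc$ the data satisfy all the assumptions of \cite{BM}. The force is smooth for $t>0$ and singular at one point at $t=0$. The theorem does not decide the case $f=0$, and it does not cover solutions that violate the energy inequality.

The force is a succession of smooth pulses, called gates, whose scales shrink to zero as $t\downarrow0$. They make every solution carry a sign $s_k$ at certain times $t_k\downarrow0$. Up to events of summable probability,
\[
s_{k-1}=s_k\,\xi_k ,
\]
where $\xi_k$ is a random sign read from the increments of $W$ on $[t_k,t_{k-1}]$. Such a chain cannot be a function of $W$. This is the mechanism of Tsirelson's example \cite{Ts}. To realise it we build gates that act on small perturbations as linear maps of rank one, and then as polynomials in one variable. Since uniqueness is not available, the gates must control all solutions. Here supercriticality helps: the energy bound improves under each increase of scale.

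Martingale solutions for noise depending on $\nabla u$ were obtained in bounded domains by Flandoli and G\k{a}tarek \cite{FG}, and in $\R^d$ by Mikulevicius and Rozovskii \cite{MR}. The method of \cite{BM} was developed further in \cite{Mo,BMO}. For additive noise, Bensoussan and Temam \cite{BT} selected solutions measurably, but such a selection need not be adapted. Strong solutions outside the Leray--Hopf class were constructed on the torus by Hofmanov\'a, Zhu and Zhu \cite{HZZ}, and strong measure-valued solutions by Gess and Lasarzik \cite{GL}. To our knowledge the question has remained open within the Leray--Hopf class.

The closest negative results concern uniqueness. Albritton, Bru\'e and Colombo \cite{ABC,ABC2} found two Leray--Hopf solutions for a force with the same scale-invariant bound as ours, and stochastic versions are in \cite{BJLZ,HZZ2}. A recent unforced construction by a cascade of scales is \cite{HQSZ}. Non-uniqueness does not exclude strong solutions. We use the linear instability theorem of \cite{ABC}. The view of a fluid as a circuit of gates is due to Tao \cite{Tao}, and our quadratic gate imitates renormalisation near a homoclinic tangency \cite{PT}.

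Section \ref{S:setting} fixes notation and defines gates, and Section \ref{S:comp} proves the compactness results for them. The assumptions and notions of solution are in Section \ref{S:SNS}. Existence is proved in Section \ref{S:exist} and illustrated in Section \ref{S:example}. Section \ref{S:3D} contains the main theorem. The linear and the polynomial gates are constructed in Appendices A and B.

\section{Functional setting}\label{S:setting}

\subsection{Basic definitions}

Let $\vc$ be the space of divergence-free fields in $C_c^\infty(\oc;\R^d)$, and let $H$ and $V$ be its closures in $L^2$ and $H^1$. Fields are extended by zero outside $\oc$. We write $(\cdot,\cdot)$ and $|\cdot|$ for the product and norm of $L^2$, and put
\[
\|u\|=|\nabla u|,\qquad \langle\ac u,v\rangle=(\nabla u,\nabla v),\qquad \langle B(u,w),v\rangle=b(u,w,v)=\int(u\cdot\nabla w)\cdot v,
\]
and $B(u)=B(u,u)$. The space $D(\ac)=\{u\in V:\ac u\in H\}$ has the graph norm, and $\HS$ denotes Hilbert--Schmidt operators. For $d=3$ we use $b(u,w,v)=-b(u,v,w)$, the Sobolev inequalities in $\R^3$, and the interior regularity $D(\ac)\subset H^2_{loc}(\oc)\subset C^{1/2}_{loc}(\oc)$.

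\subsection{Gates}

Let $X$ be the space $H$ for $\oc=\R^3$, and let $\LP$ be the projection of $L^2$ onto $X$. The operator $v\mapsto(\psi,v)e$ is denoted by $e\psi^*$. A \emph{similarity} of ratio $\Lambda>0$ and centre $y$ is a map
\[
(gv)(x)=\Lambda R^Tv(y+\Lambda Rx),\qquad R\in O(3).
\]
With time measured in units of $\Lambda^2$, it is a symmetry of the Navier--Stokes equations. Note that $|gv|=\Lambda^{-1/2}|v|$. The pure dilation is denoted by $g_\Lambda$.

\begin{definition}
A \emph{gate} is a triple $(T,a,g)$, where $T>0$, $a\in C_c^\infty((0,T)\times\R^3;\R^3)$ is divergence-free, and $g$ is a similarity. Its \emph{linear part} is $L=gU(T)$, where $U(t)$ is the solution operator in $X$ of
\begin{equation}\label{lin}
\partial_tw+\ac w+B(a,w)+B(w,a)=0 .
\end{equation}
The gate is \emph{passive} if $a=0$, and a \emph{control} if $g$ is the identity.
\end{definition}

The product $\mathsf G'\mathsf G$ is the gate obtained by running $\mathsf G$ and then running $\mathsf G'$ in the rescaled variables. Linear parts and ratios multiply. We write
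\[
L=S+\kc,\qquad S=ge^{T\Delta}.
\]
Since $a$ has compact support, $\kc$ is compact by Duhamel's formula and the Aubin--Lions lemma. Hence the essential norm of $L$ is $\|S\|=\Lambda^{-1/2}$. Both $L$ and $L^*$ map $X$ into every Sobolev space. The operator $L$ is continuous in $a\in L^2(0,T;L^\infty)$, and smooth along finite-dimensional linear families of fields $a$.

\section{Compactness results}\label{S:comp}

In this section $d=3$ and $0\in\oc$. We study perturbations of the flow $a$, keeping track of the energy $D$ that they have lost anomalously.

\begin{definition}
Let $(T,a,g)$ be a gate with $a$ supported in $(0,T)\times\oc$. Let $z\in L^\infty(0,T;V)$, $F\in L^2(0,T;V')$ and $\lambda\ge0$. A \emph{trajectory} consists of $w\in C([0,T];H_w)\cap L^2(0,T;V)$ and $D:[0,T]\to[0,\infty)$ such that
\begin{gather}
\partial_tw+\ac w+B(a+z,w)+B(w,a+z)+\lambda B(w)=F,\label{traj}\\
\bigl[\,|w|^2+D\,\bigr]_0^t+2\int_0^t\|w\|^2=2\int_0^t\bigl(b(w,w,a+z)+\langle F,w\rangle\bigr),\qquad t\le T.\label{en}
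\end{gather}
Its \emph{input} and \emph{output} are the following vectors of $X\times\R$:
\[
\w=\bigl(w(0),D(0)^{1/2}\bigr),\qquad \w^+=\bigl(w^+,\Lambda^{-1/2}D(T)^{1/2}\bigr),\quad\text{where } w^+=gw(T).
\]
\end{definition}

We identify $v\in X$ with $(v,0)$, and write $(\psi,\w)$ for $(\psi,w(0))$. Put
\[
\nu=\|F\|_{L^2(0,T;V')},\qquad \vk=\|z\|_{L^\infty(0,T;L^6)}+\operatorname{dist}(0,\R^3\setminus\oc)^{-1}.
\]
A trajectory is \emph{free} if $\nu=\vk=0$. It is \emph{linear} if $\lambda=0$ and $z=0$, and then $D$ is constant. Unless stated otherwise, $\lambda=1$. Replacing $(w,D,F)$ by $(w/r,D/r^2,F/r)$ multiplies $\lambda$ by $r$.

Let $\vk\le1$ and $r=|\w|+\nu$. Gronwall's lemma gives
\begin{equation}\label{bound}
\sup_t\bigl(|w|^2+D\bigr)+\int_0^T\|w\|^2\le Cr^2,\qquad \|w\otimes w\|_{L^{4/3}(0,T;L^2)}\le Cr^2 .
\end{equation}
Here and below the constants depend on the gate but not on $\oc$.

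Let $\phi$ solve the adjoint of \eqref{lin} in $\oc$, with $\phi(T)=g^*\chi$. Maximal regularity in Hilbert spaces gives $\|\phi(0)\|_V\le C|\chi|$. If $g^*\chi\in V$, it also gives $\phi\in L^\infty(0,T;V)\cap H^1(0,T;H)$, so $\phi$ is an admissible test function in \eqref{traj}. Thus, if $\tilde w$ is the linear trajectory with the same $w(0)$ and $F$,
\begin{equation}\label{dual}
|(\chi,w^+-\tilde w^+)|\le C\|\chi\|_{H^1}(r^2+\vk r).
\end{equation}
For a free trajectory we have the exact formula
\begin{equation}\label{dual0}
(\chi,w^+)=(\chi,Lw(0))+\int_0^Tb(w,\phi,w)\,dt .
\end{equation}

\begin{lemma}\label{L:comp}
Let $(w_n,D_n)$ be trajectories of a fixed gate with $\w_n$ bounded, $\lambda_n\to\lambda$ and $\vk_n+\nu_n\to0$. There is a free trajectory $(w,D)$ with coefficient $\lambda$ such that, along a subsequence,
\[
w_n\to w\ \text{ in }C([0,T];X_w),\qquad w_n\otimes w_n\rightharpoonup w\otimes w\ \text{ in }L^{4/3}(0,T;L^2),\qquad |\w_n|\to|\w|,
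\]
and $\limsup|\w_n^+-v|\le|\w^+-v|$ for every $v\in X$.
\end{lemma}

\begin{proof}
Each divergence-free $\chi\in C_c^\infty(\R^3)$ is a test function for large $n$. By \eqref{traj} and \eqref{bound}, the functions $(w_n,\chi)$ are equicontinuous. So a subsequence converges in $C([0,T];X_w)$ and weakly in $L^2(0,T;H^1)$. By Rellich's theorem and Ehrling's inequality it converges strongly in $L^2(0,T;L^2_{loc})$. We can therefore pass to the limit in $w_n\otimes w_n$, in \eqref{traj}, and on the right of \eqref{en}.

Put $D(0)=\lim|\w_n|^2-|w(0)|^2$ and define $D(t)$ by \eqref{en}. Lower semicontinuity of the dissipation gives
\[
\limsup\bigl(|w_n(t)|^2+D_n(t)\bigr)\le|w(t)|^2+D(t).
\]
Together with weak convergence, this proves $D\ge0$ and the last assertion.
\end{proof}

\begin{lemma}\label{L:lin}
For each gate there are $\vk_0,C>0$ such that
\[
|\w^+-Lw(0)|\le3\Lambda^{-1/2}|\w|+C\nu\qquad\text{whenever }\vk+|\w|\le\vk_0 .
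\]
For linear trajectories the condition $\vk\le\vk_0$ suffices.
\end{lemma}

\begin{proof}
Suppose this fails for a sequence with $\vk_0=1/n$ and $C=n$. By \eqref{bound}, $\nu_n=o(|\w_n|)$. Normalise so that $|\w_n|=1$. The limit in Lemma \ref{L:comp} is linear, so $|\w^+-Lw(0)|\le\Lambda^{-1/2}$. Since $\kc$ is compact, also $\limsup|L(w_n(0)-w(0))|\le\Lambda^{-1/2}$. Thus $\limsup|\w_n^+-Lw_n(0)|\le2\Lambda^{-1/2}$, a contradiction.
\end{proof}

\section{Stochastic Navier--Stokes equations}\label{S:SNS}

\textbf{Assumptions.} The process $W$ is cylindrical on a separable Hilbert space $Y$.
\begin{description}
\item[(H.1)] $u_0\in H$ and $f\in L^1(0,T;H)+L^2(0,T;V')$.
\item[(H.2)] $G$ maps $V$ into $\HS(Y,H)$, and for some $\eta>0$ and $C$,
\[
\|G(u)\|_{\HS}^2\le(2-\eta)\|u\|^2+C(1+|u|^2).
\]
\item[(H.3)] For each $\psi\in\vc$, the map $u\mapsto G(u)^*\psi$ takes weakly convergent sequences of $V$ to convergent sequences of $Y$. Moreover, for all $\eps,N>0$,
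\[
|G(u)^*\psi|_Y^2\le\eps\|u\|^2+C_{\psi,\eps,N}\qquad\text{if }|u|\le N .
\]
\end{description}
Assumption (H.2) is condition (G) of \cite{BM}. The first part of (H.3) follows from their (G$^{**}$) and Rellich's theorem. The second part follows from their (G$^*$), even with $\eps=0$.

\begin{definition}
A \emph{martingale solution} of \eqref{NS} consists of a stochastic basis, a cylindrical Wiener process $W$ on it, and a progressively measurable $u$ with paths in $C([0,T];H_w)\cap L^2(0,T;V)$, such that \eqref{NS} holds when integrated in time and tested with any $\psi\in\vc$. It is \emph{strong} if $u$ is adapted to the augmented filtration of $W$. For constant $G$ it is a \emph{Leray--Hopf} solution if, almost surely, for all $t$,
\begin{equation}\label{LH}
D(t):=|u_0|^2+2\int_0^t\langle f,u\rangle+2\int_0^t(u,G\,dW)+t\|G\|_{\HS}^2-|u(t)|^2-2\int_0^t\|u\|^2\ \ge\ 0 .
\end{equation}
\end{definition}

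The energy inequality is required from time $0$ only. Theorem \ref{T:main} therefore applies also to all smaller classes, such as suitable weak solutions satisfying \eqref{LH}.

\section{Existence of solutions}\label{S:exist}

\begin{theorem}\label{T:exist}
Let $\oc\subset\R^d$ be open, $d\ge2$, and assume (H.1)--(H.3). Then \eqref{NS} has a martingale solution with
\[
\E\Bigl[\sup_{t\le T}|u(t)|^2+\int_0^T\|u\|^2\,dt\Bigr]<\infty .
\]
If $G$ is constant, it can be chosen to be a Leray--Hopf solution.
\end{theorem}

\subsection{Faedo--Galerkin approximation and tightness}

Choose an $H$-orthonormal sequence $(\varphi_i)\subset\vc$ such that every element of $\vc$ is a $C^1$ limit of linear combinations of the $\varphi_i$ supported in one compact set. Project \eqref{NS} on the span of $\varphi_1,\dots,\varphi_n$. After subtracting the primitive of the projected force, we get a finite-dimensional equation whose coefficients are continuous by (H.3). It has a weak solution $(u_n,W_n)$ up to explosion \cite[Chapter IV]{IW}.

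Write $f=f_1+f_2$ as in (H.1). Then
\[
2\langle f,u\rangle\le|f_1|(1+|u|^2)+\tfrac\eta2\|u\|_V^2+C|f_2|_{V'}^2 .
\]
It\^o's formula, (H.2), and the Gronwall and Burkholder--Davis--Gundy inequalities exclude explosion and give
\begin{equation}\label{apr}
\sup_n\E N_n<\infty,\qquad N_n:=\sup_t|u_n(t)|^2+\int_0^T\|u_n\|^2 .
\end{equation}

Fix $i$ and consider $(u_n,\varphi_i)$ on the event $\{N_n\le N\}$. Its drift is bounded by $C(\|u_n\|+N+|f_1|+|f_2|_{V'})$. By (H.3), the quadratic variation of its martingale part over $[s,t]$ is at most $\eps N+C_{\eps,N}(t-s)$, for every $\eps>0$. Representing this martingale as a time-changed Brownian motion, we see that $(u_n,\varphi_i)$ is tight in $C[0,T]$.

\subsection{Proof of Theorem \ref{T:exist}}

Apply Skorokhod's theorem to the coordinates of $u_n$ and $W_n$ together with $N_n$. They take values in the Polish space $C([0,T];\R^{\mathbb N})^2\times\R$. So we may assume that they converge almost surely. In particular $\sup_nN_n<\infty$ almost surely. As in Lemma \ref{L:comp}, $u_n\to u$ in $C([0,T];H_w)$, weakly in $L^2(0,T;V)$, and strongly in $L^2(0,T;L^2_{loc})$. Thus all drift terms converge. The limit $W$ is a Wiener process for the filtration generated by $(u,W)$.

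Next, for $\psi\in\vc$, almost surely
\begin{equation}\label{Gconv}
G(u_n)^*\psi\to G(u)^*\psi\quad\text{in }L^2(0,T;Y).
\end{equation}
To see this, put $E_n=\{t:\|u_n(t)\|\le K\}$. For each $t$, any subsequence of $u_n(t)$ that is bounded in $V$ converges weakly in $V$ to $u(t)$. By (H.3) and dominated convergence, the squared difference in \eqref{Gconv} has integral over $E_n$ tending to zero. The complement $E_n^c$ has measure at most $N_n/K^2$. The integral over it is at most
\[
2\eps N_n+2C_\eps N_nK^{-2}+2\int_{E_n^c}|G(u)^*\psi|_Y^2 .
\]
Letting $K\to\infty$ and then $\eps\to0$ proves \eqref{Gconv}.

When Wiener processes converge uniformly and adapted integrands converge in $L^2(0,T)$, both in probability, the stochastic integrals converge in probability in $L^2(0,T)$ \cite[Lemma 2.1]{DGT}. So \eqref{NS} holds for each $\varphi_i$, and by density for all $\psi\in\vc$. The moment bound follows from \eqref{apr} and Fatou's lemma.

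If $G$ is constant, then $G^*$ is compact, so $G^*u_n\to G^*u$ in $L^2(0,T;Y)$. Passing to the limit in the energy equality for $u_n$ gives \eqref{LH} for almost all $t$. Weak continuity extends it to all $t$. \qed

\section{An example}\label{S:example}

Let $d\le3$, let $\oc'\subset\oc$ be a ball, and let $v\in H\setminus\{0\}$. Let $P_H$ be the projection onto $H$. Take vector fields $b_i$ with $\sum\|b_i\|^2_{W^{1,\infty}}<\infty$ and $\sum(b_i\cdot\zeta)^2\le(2-2\eta)|\zeta|^2$ for all $\zeta\in\R^d$. For $y\in\ell^2$ put
\[
G(u)y=y_0\,\|u\|_{L^4(\oc')}^{1/2}\,v+\sum_{i\ge1}y_i\,P_H(b_i\cdot\nabla u).
\]
Integration by parts and the compact embedding $V\subset L^4(\oc')$ give (H.2) and (H.3). This coefficient is not Lipschitz and violates (G$^*$) of \cite{BM}.

\section{3D equations without strong solutions}\label{S:3D}

\begin{theorem}\label{T:main}
Let $\oc\subset\R^3$ be a non-empty open set, let $u_0=0$, and let $G\in\HS(Y,D(\ac))$ be constant and non-zero. There are a point $x_*\in\oc$ and a deterministic force $f$, smooth for $t>0$ and supported in a compact subset of $\oc$, with
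\begin{equation}\label{fsize}
|f(t,x)|\le Ct^{-3/2}\,1_{\{|x-x_*|\le C\sqrt t\}},
\end{equation}
and there are $t_k\downarrow0$ and $\psi_k\in L^2$, with the following property. For every Leray--Hopf martingale solution of \eqref{NS} on any interval $[0,\tau]$, the signs
\[
s_k=\sign\bigl(u(t_k)-GW(t_k),\psi_k\bigr)\in\{-1,1\}
\]
satisfy
\begin{equation}\label{indep}
\E\bigl|\E(s_k\mid W)\bigr|\le C2^{-k}\qquad\text{for all large }k .
\end{equation}
In particular, no such solution is strong.
\end{theorem}

By \eqref{fsize}, $|f(t)|\le Ct^{-3/4}$ and $\|f(t)\|_{L^{6/5}}\le Ct^{-1/4}$. Hence $f\in L^1(0,T;L^2)\cap L^2(0,T;V')$, and Leray--Hopf martingale solutions exist by Theorem \ref{T:exist}.

\subsection{Linear and polynomial gates}

\begin{proposition}\label{P:lin}
There is a rank-one projection $\Pi_0=e_0\psi_0^*$ in $X$ such that, for every $\alpha>0$, there are gates $\sA_\pm$ and numbers $\kappa_\pm>0$ with
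\[
\|L_\pm-\kappa_\pm\Pi_0\|\le\alpha\kappa_\pm,\qquad \Lambda_\pm\ge2,\qquad \kappa_-\le\tfrac12,\qquad \kappa_+\ge2\Lambda_+^2 .
\]
\end{proposition}

\begin{proof}
See Appendix A.
\end{proof}

Taking essential norms gives $\Lambda_\pm^{-1/2}\le\alpha\kappa_\pm$.

We add to $\sA_+$ a short piece that will detect the noise. The fields $\partial_1\psi_0,\partial_2\psi_0,\partial_3\psi_0$ are linearly independent. So there are divergence-free $h_i\in C_c^\infty$ with $(\partial_jh_i,\psi_0)=\delta_{ij}$. Let $\mathsf H$ be a control with field $\sum_{i=1}^3\zeta_i(t)h_i$, where the $\zeta_i$ are non-zero cut-offs with values in $[0,1]$ and disjoint supports. We replace $\sA_+$ by $\mathsf H\sA_+$. If $\mathsf H$ is short enough, this only changes $\alpha$ to $O(\alpha)$. Constants in $O(\alpha)$ depend only on $\Pi_0$ and the $h_i$. We fix $\alpha$ small.

Each $L_\pm$ has a simple dominant eigenvalue $\mu_\pm=\kappa_\pm(1+O(\alpha))$, with eigenprojection $\Pi_\pm=\Pi_0+O(\alpha)$. Let $i,j\to\infty$ with $\mu_-^i\mu_+^j\in[8,8\mu_+]$. The linear part of $\sA_-^i\sA_+^j$ is then $\mu_-^i\mu_+^j\Pi_-\Pi_++o(1)$. So we can fix a gate $\sA=\sA_-^i\sA_+^j$, of ratio $\Lambda_\sA$, whose linear part is $\mu\Pi+L'$, where
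\begin{equation}\label{A}
\begin{gathered}
\mu\ge2,\qquad \Pi^2=\Pi=e\psi^*=\Pi_0+O(\alpha),\qquad \Pi L'=L'\Pi=0,\\
\|I-\Pi\|\bigl(\|L'\|+3\Lambda_\sA^{-1/2}\bigr)\le\sigma:=\tfrac12\mu^{-2}.
\end{gathered}
\end{equation}
We normalise $|e|=|e_0|$. From now on we use $\Pi$ in place of $\Pi_0$.

\begin{lemma}\label{L:prod}
If $\|L_j-\kappa_j\Pi\|=O(\alpha)\kappa_j$ with $\kappa_j>0$, then every product $L$ of the $L_j$, of any length, satisfies
\[
\|L-\kappa(L)\Pi\|=O(\alpha)\kappa(L),\qquad \kappa(L):=(\psi,Le)>0 .
\]
Consequently $\kappa(L_1L_2)=\kappa(L_1)\kappa(L_2)(1+O(\alpha))$ for any two such products.
\end{lemma}

\begin{proof}
Each $L_j$ maps the cone $\{|v-\Pi v|\le(\psi,v)\}$ into the cone $\{|v-\Pi v|\le O(\alpha)(\psi,v)\}$. Every unit vector is a difference of two bounded vectors of the first cone. Hence $\|(I-\Pi)L\|=O(\alpha)\|L\|$. The same argument for the adjoints bounds $L(I-\Pi)$. Finally $\Pi L\Pi=\kappa(L)\Pi$.
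\end{proof}

Let $\mathcal P_N$ be the set of compositions of $N$ maps of the form $x\mapsto bx+x^2$, $b\in\R$.

\begin{proposition}\label{P:poly}
After a common change of sign of $e$ and $\psi$ if necessary, there are levels $\delta^{(n)}\downarrow0$ with the following property. Let $p\in\mathcal P_N$ and $K,\eps>0$. For all large $n$ there are a gate and constants $\vk_0,C$ such that, with $\delta=\delta^{(n)}$,
\begin{equation}\label{poly}
\bigl|\w^+-\delta\,p\bigl((\psi,\w)/\delta\bigr)e\bigr|\le\eps|\w|+C\nu\qquad\text{if }|\w|\le K\delta,\ \vk\le\vk_0 .
\end{equation}
The gate is a product of copies of $\sA_\pm$ and of members of one fixed family $\mathsf N_s=(T,a_0+sa_1,g)$, $|s|\le s_0$, of ratio at least $2$. Its duration and similarity depend only on $n$ and $N$.
\end{proposition}

\begin{proof}
See Appendix B.
\end{proof}

The error in \eqref{poly} is relative to $|\w|$. This will allow one gate to amplify arbitrarily weak signals while keeping all other solutions bounded.

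We need one more family of gates. By Lemma \ref{L:couple} and \eqref{dip} in Appendix A, there are a control, a similarity $g$ and $v_*\in X$ with $(\psi,v_*)\ne0$ and the following property. Let $\mathsf C_\Lambda$ be this control followed by the passive gate $(\Lambda^2,0,gg_\Lambda)$. Then
\begin{equation}\label{C}
\Lambda^3L_{\mathsf C_\Lambda}e\to v_*\qquad(\Lambda\to\infty).
\end{equation}
We call $\sA_\pm$, $\mathsf N_s$ and $\mathsf C_\Lambda$ (with $\Lambda$ large) \emph{elementary}.

\subsection{The force and a priori estimates}

Fix $y_0\in Y$ and a closed ball $\mathcal B\subset\oc$ on which $Gy_0$ does not vanish. A \emph{frame} is a similarity $g$ through which fields on $\oc$ are read; its ratio $\ell$ is its \emph{scale}. A gate $(T,a,g')$ run in this frame lasts a time $T\ell^2$, contributes the flow $g^{-1}a$, and leads to the frame $g'g$.

Take any sequence of elementary gates, infinite towards the past. Let it end in a frame of small scale centred at the centre of $\mathcal B$. This determines all earlier frames. Each elementary gate has ratio $\Lambda\ge2$, duration at most $C\Lambda^2$ and centre of size at most $C\Lambda$. Its field lies in a fixed bounded subset of $C_c^\infty$. Hence the total duration is finite, and we let the sequence start at $t=0$. A frame of scale $\ell$ is reached at a time $t\le C\ell^2$, and its centre is within $C\ell$ of a point $x_*$.

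The gates contribute a flow $\bar u$, smooth for $t>0$ and supported in $\mathcal B$. We extend it by zero after the last gate and put
\[
f=\partial_t\bar u-\Delta\bar u+\bar u\cdot\nabla\bar u .
\]
Then \eqref{fsize} holds. All these constants are independent of the sequence.

Let $u$ be a Leray--Hopf martingale solution, and put $z=GW$ and $v=u-z$. It\^o's product rule for $(u,z)$ and $|z|^2$ turns \eqref{LH} into
\begin{equation}\label{ven}
|v(t)|^2+D(t)+2\int_0^t\|v\|^2=2\int_0^t\bigl((f-\ac z,v)+b(v+z,v,z)\bigr).
\end{equation}
Put $w=v-\bar u$. Testing the equation of $v$ with $\bar u$ shows that, in the frame of each gate, $(w,D)$ is a trajectory with
\begin{equation}\label{F}
F=-B(a,z)-B(z,a)-\ac z-B(z).
\end{equation}

Let $Z$ be the supremum of $\|z\|_{D(\ac)}$, in the original variables, up to the end of the gate. If the gate ends at time $t$, then $\E Z^2\le Ct$. In a frame of scale $\ell$ we have
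\[
\|z\|_{L^\infty(\operatorname{supp}a)}\le C\ell Z,\quad |\ac z|\le\ell^{3/2}Z,\quad \|z\|_{L^4}^2\le C\ell^{1/2}Z^2,\quad \|z\|_{L^6}\le C\ell^{1/2}Z .
\]
Therefore, with $C$ depending on the gate,
\begin{equation}\label{small}
\nu\le C(\ell Z+\ell^{1/2}Z^2),\qquad \vk\le C(\ell+\ell^{1/2}Z).
\end{equation}

On $\{Z\le1\}$, identity \eqref{ven} and Gronwall's lemma give
\[
(|v|^2+D)^{1/2}(t)\le C\Bigl(\int_0^t|f|+t^{1/2}\Bigr).
\]
If a gate $\mathsf C_\Lambda$ ends at time $t$ and scale $\ell$, then $\int_0^t|f|\le C(\ell/\Lambda)^{1/2}$. So for \emph{every} solution its output satisfies
\begin{equation}\label{reset}
|\w^+|\le C(\Lambda^{-1/2}+\ell^{1/2})\qquad\text{on }\{Z\le1\}.
\end{equation}

\subsection{Storing and transferring a sign}

Put $p_0(x)=x^2-\frac76x$, $p_*=p_0\circ p_0$ and $I=[-\frac7{20},\frac7{12}]$. The map $p_0$ is decreasing on $I$ and sends $I$ into its interior. So $p_*$ is increasing on $I$. Its fixed points there are $0$, with $p_*'(0)>1$, and the attracting points
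\[
x_+=\tfrac12,\qquad x_-=-\tfrac13 .
\]

\begin{lemma}\label{L:hold}
Let $c_1,\eps>0$. For every sufficiently small level $\delta$ there is a gate $\mathsf R$ with the following property. Given $\varsigma>0$, there are $m_0$ and $\vk_0$ such that the following holds for all $m\ge m_0$. Consider a trajectory of $\mathsf R^m$ with $\vk+\nu\le\vk_0$ in each factor and $|\w|\le\delta/(4|\psi|)$. Put $x=(\psi,w^+)/\delta$. Then:
\begin{description}
\item[(i)] $x\in I$ and $|\w^+-\delta xe|\le\eps\delta$;
\item[(ii)] if $\pm(\psi,\w)\ge c_1|\w|\ge\varsigma$, then $|x-x_\pm|\le\eps$.
\end{description}
\end{lemma}

\begin{proof}
Apply Proposition \ref{P:poly} to $p_*$, with $K=1+|e|+1/|\psi|$ and a small accuracy $\eps'$. Let $\w_j$ be the successive inputs, and $x_j=(\psi,\w_j)/\delta$. Then $|x_0|\le1/4$. If $\vk_0$ is small, $\w_{j+1}=\delta(p_*(x_j)e+O(\eps'))$. Induction gives (i).

In case (ii), take $\vk_0$ so small that $C\nu\le\eps'\varsigma$ in \eqref{poly}. Induction gives $|\w_j|\le C\delta|x_j|$, $\delta|x_j|\ge\varsigma$, and
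\[
x_{j+1}=p_*(x_j)+O(\eps'|x_j|),
\]
with constants depending only on $c_1$. Thus $x_j$ keeps its sign and grows geometrically while it is small. It then reaches the $\eps$-neighbourhood of $x_\pm$ and stays there.
\end{proof}

\begin{lemma}\label{L:entry}
There is $c_1>0$ with the following property. Given small $\delta,\delta',\eps>0$, there are $\varsigma>0$ and a product $\mathsf E$ of elementary gates such that, at all sufficiently small scales and on $\{Z\le1\}$:
\begin{description}
\item[(i)] $|\w^+|\le\delta'/(4|\psi|)$ for every solution;
\item[(ii)] if $|\w|\le2|e|\,|(\psi,\w)|$ and $\eps\delta\le|(\psi,\w)|\le3\delta$, then $|(\psi,w^+)|\ge c_1|\w^+|\ge\varsigma$, and $(\psi,w^+)$ has the sign of $(\psi,v_*)(\psi,\w)$.
\end{description}
\end{lemma}

\begin{proof}
Take $\mathsf E=\mathsf C_\Lambda\sA^j\sA_-^{j'}$ and $c_1=|(\psi,v_*)|/(2|v_*|)$. First choose $\Lambda$ so large that \eqref{reset} gives (i) and the error in \eqref{C} is small.

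Next choose $j$ large. By \eqref{A}, the linear part of $\mathsf C_\Lambda\sA^j$ is $\mu^j\Lambda^{-3}v_*\psi^*$ up to a small relative error. The inverse square root of its ratio is negligible compared with $\mu^j\Lambda^{-3}$. So Lemma \ref{L:lin} gives (ii), provided the input of this gate lies in the cone of (ii), is small, and is large compared with $\nu$.

By Lemma \ref{L:lin} again, $\sA_-$ preserves that cone and multiplies $(\psi,\w)$ by $\kappa_-(1+O(\alpha))$, as long as $\nu$ is negligible. Choose $j'$ large, and finally use \eqref{small} to choose the scale.
\end{proof}

\subsection{Reading the noise}

The next gate attenuates the signal until it is comparable to the noise, and then amplifies their sum.

\begin{lemma}\label{L:read}
There is $C_0$ with the following property. Given $\eps\in(0,1)$, there are $K,\delta_0>0$ such that the following holds for all $\delta\le\delta_0$, all $\theta\in(0,\frac14]$, and every final frame of sufficiently small scale. There are
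\begin{itemize}
\item a gate $\mathsf M=\sA_+^{m'}\sA_-^m$ ending in that frame, and a number $\rho\in[\theta/C_0,\theta]$;
\item a centred Gaussian variable $\gamma$ of variance at least $1$, determined by the increments of $W$ during $\mathsf M$;
\end{itemize}
such that, outside an event of probability $\eps$, the conditions $x\in I$ and $|\w-\delta xe|\le\eps\delta$ imply
\[
\Bigl|\frac{(\psi,w^+)}{\rho\delta}-x-\gamma\Bigr|\le C_0\eps,\qquad |\w^+|\le K\rho\delta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the lengths.} Number the factors $j=0,\dots,n-1$, where $n=m+m'$. Let $\ell_0,\dots,\ell_n$ be the scales. Let $L_j$ be the linear part of the $j$-th factor \emph{in the rescaled domain}, preceded by the projection onto the space $H$ of that domain. By Lemma \ref{L:lin}, $\|L_j-\kappa_\pm\Pi\|=O(\alpha)\kappa_\pm$ when $\ell_n$ is small. Put
\[
\pi_{j,i}=(\psi,L_{j-1}\cdots L_ie),\qquad \pi_j=\pi_{j,0}.
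\]
By Lemma \ref{L:prod}, $\|L_{j-1}\cdots L_i\|\asymp\pi_{j,i}\asymp\pi_j/\pi_i$.

We add factors backwards from the final frame. Each copy of $\sA_+$ multiplies $\ell_m^2\pi_{n,m}$ by a number in $[\frac32,C]$. Let $m'$ be the first length for which
\[
\ell_m^2\pi_{n,m}\ge K_0\theta\delta,
\]
where the constant $K_0$ is fixed in Step 4. Then let $m$ be the first length for which $\rho:=\pi_n\le\theta$. We have $\rho\asymp\theta$, and $m,m'\to\infty$ as $\ell_n\to0$. The numbers $\pi_j$ decrease geometrically up to $j=m$ and then increase geometrically. Hence
\begin{equation}\label{geo}
\sum_j\pi_j\le C,\qquad \ell_j^2/\pi_j\le C\delta\,(2/3)^{|j-m|}.
\end{equation}

\emph{Step 2: nonlinear terms.} By \eqref{small}, $\E\nu_j\le C\ell_j^2$. So outside an event of probability $\eps/2$ we have
\[
Z\le1,\qquad \sum_j\nu_j/\pi_j\le C\delta/\eps,\qquad \sum_j\vk_j\le C\ell_n^{1/2}.
\]
Let $\w_j$ be the successive inputs, with first components $w_j$, and put $r_j=|\w_j|+\nu_j$. Let $\tilde w_j$ be the corresponding values of the linear trajectory with the same initial value and forcing. Then $|\tilde w_j|\le C\pi_j\delta/\eps$.

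Let $\chi\in C_c^\infty$ be divergence-free. The field $L_{i+1}^*\cdots L_{j-1}^*\chi$ has $H^1$ norm at most $C_\chi\pi_j/\pi_i$. Summing \eqref{dual} over the factors gives
\begin{equation}\label{sum}
|(\chi,w_j-\tilde w_j)|\le C_\chi\pi_j\sum_{i<j}(r_i^2+\vk_ir_i)/\pi_i .
\end{equation}
Fix such a $\chi_0$ with $|\chi_0-\psi|\le\alpha$. As long as $|\w_j|$ is small, Lemma \ref{L:lin} gives
\[
\frac{|\w_{j+1}|}{\pi_{j+1}}\le\frac12\frac{|\w_j|}{\pi_j}+C\,\frac{|(\chi_0,w_j)|+\nu_j}{\pi_j}.
\]
Suppose $r_i\le K'\delta\pi_i$ for $i<j$. By \eqref{geo}, the sum in \eqref{sum} is then at most $C(K'^2\delta^2+K'\delta\ell_n^{1/2})$. Induction therefore proves this bound on all $r_j$, with $K'=C/\eps$, when $\delta$ and $\ell_n$ are small. This gives $|\w^+|\le K\rho\delta$.

Now take $\chi$ with $|\chi-\psi|\le\eps^2$ in \eqref{sum}, and decrease $\delta_0$ and $\ell_n$. We obtain
\[
|(\psi,w_n-\tilde w_n)|\le C\eps\rho\delta .
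\]

\emph{Step 3: linear terms.} Let $\phi$ be the adjoint solution ending at $\psi$, projected onto $H$. Then
\[
(\psi,\tilde w_n)=\rho\delta\bigl(x+O(\eps)\bigr)+\sum_j\int\langle F,\phi\rangle\,dt .
\]
In \eqref{F}, drop $B(z)$ and subtract from $z$ its value at the start of $\mathsf M$. The last sum becomes a centred Gaussian variable, which we call $\rho\delta\gamma$. The expected modulus of the change is at most
\[
C\rho\sum_j(\ell_j^{5/2}+\ell_0\ell_j)/\pi_j .
\]
Since $\ell_0\le2^{-j}\ell_j$ and $m\to\infty$, this is $o(\rho\delta)$ as $\ell_n\to0$, by \eqref{geo}. So the change is at most $\eps\rho\delta$ outside an event of probability $\eps/2$.

\emph{Step 4: the variance.} The standard deviation of a linear functional of $W$ is at least its modulus on any path of Cameron--Martin norm $1$. Consider the control $\mathsf H$ at the end of the factor $j=m$. It runs at scale $\ell=\ell_{m+1}$; let $s$ be its time variable. The path $\ell\,\zeta_i(s)y_0$ has Cameron--Martin norm at most $C$. In the frame it produces
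\[
z=\ell^2\zeta_i(s)\bigl(c+o(1)\bigr)\quad\text{on }\operatorname{supp}a,
\]
where $c\in\R^3$ and $|c|\ge\min_{\mathcal B}|Gy_0|$. So the part of \eqref{F} linear in $z$ is $-\ell^2\zeta_i^2\,c\cdot\nabla h_i+o(\ell^2)$ in $L^2(V')$. By Lemma \ref{L:prod} and the shortness of $\mathsf H$,
\[
(\partial_jh_i,\phi(s))=\pi_{n,m+1}\bigl(\pm\delta_{ij}+O(\alpha)\bigr).
\]
Choose $i$ with $|c_i|\ge|c|/2$. Then $\rho\delta\gamma$ has standard deviation at least $c'\ell_m^2\pi_{n,m}\ge c'K_0\rho\delta$, where $c'>0$ does not depend on $K_0$. Take $K_0=1/c'$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\emph{Step 1: a sine function.} Put $\omega=\pi/(x_+-x_-)=6\pi/5$. Let $T_N$ be the $N$-th iterate of $y\mapsto y^2-2$, so that $T_N(2\cos\vartheta)=2\cos2^N\vartheta$. If $\vartheta\in(0,\pi)$ and $\cos2^N\vartheta=0$, then
\[
p_\vartheta(y):=T_N(2\cos\vartheta+y)
\]
belongs to $\mathcal P_N$, as one sees by centring each factor on the orbit of $2\cos\vartheta$. For $\sin\vartheta$ bounded below and $y$ small,
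\[
p_\vartheta(y)=\pm2\sin\frac{2^Ny}{2\sin\vartheta}+O(2^Ny^2).
\]
The admissible $\vartheta$ are spaced by $\pi2^{-N}$. So for each $\rho\in[2^{-N}/C_0,2^{-N}]$ one of them satisfies $2^N\rho/(2\sin\vartheta)=\omega+O(2^{-N})$. For it, and for $N$ large in terms of $K\ge1$,
\begin{equation}\label{sine}
p_\vartheta(\rho y)=\pm2\sin\omega y+O(K^22^{-N}),\qquad |y|\le K|\psi| .
\end{equation}

\emph{Step 2: choice of the gates.} For large $k$ put $\eps_k=2^{-k}$, and take $K_k\ge1$ from Lemma \ref{L:read}. Choose $N_k$ so that the error in \eqref{sine} is at most $\eps_k$, and put $\theta_k=2^{-N_k}$. Choose a level $\delta_k$ so small that:
\begin{itemize}
\item Lemma \ref{L:read} applies with $\eps_k$;
\item Lemma \ref{L:hold} gives a gate $\mathsf R_k$ for $c_1$ and $\eps_k$;
\item Proposition \ref{P:poly} gives gates for the finitely many $p_\vartheta\in\mathcal P_{N_k}$, with bound $K_k$ and accuracy $\eps_k/K_k$.
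\end{itemize}
Let $\mathsf E_k$ be the gate of Lemma \ref{L:entry} for $(\delta_k,\delta_{k-1},\eps_k)$. The $k$-th \emph{stage} is
\[
\mathsf R_{k-1}^{m_k}\,\mathsf E_k\,\mathsf D_k\,\mathsf M_k ,
\]
where $\mathsf D_k$ is one of the gates for the $p_\vartheta$, and $\mathsf M_k$ comes from Lemma \ref{L:read}. It will occupy a time interval $[t_k,t_{k-1}]$.

By \eqref{small} there is $\ell_k^*>0$, independent of $m_k$, with the following property. If the stage ends at a scale below $\ell_k^*$, then all its smallness requirements on $\vk$ and $\nu$ hold on $\{Z\le1\}$, this event has probability at least $1-\eps_k$, and Lemma \ref{L:read} applies.

We now construct the stages backwards, beginning with a large index $k_0$ and a small final scale. Given the final frame of stage $k$, take $m_k\ge m_0$ so large that $\mathsf R_{k-1}^{m_k}$ starts at a scale below $\ell_{k+1}^*$. All candidates for $\mathsf D_k$ have the same similarity, so the final frame of $\mathsf M_k$ is now known. Lemma \ref{L:read} gives $\mathsf M_k$, $\rho_k$ and $\gamma_k$. Finally choose $\mathsf D_k$ so that \eqref{sine} holds for $\rho_k$. This defines the sequence of gates, and hence $f$.

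\emph{Step 3: the recursion.} Let $u$ be a Leray--Hopf martingale solution. Let $\w_k$ be its state at time $t_k$, read in the frame $g_k$ of that time. Put $x_k=(\psi,\w_k)/\delta_k$ and $s_k=\sign x_k$, with $\sign0=1$. These are the signs in the theorem, with $\psi_k=g_k^*\psi$.

Lemmas \ref{L:entry}(i) and \ref{L:hold}(i) apply to stage $k+1$ whatever its input. So on $\{Z\le1\}$,
\[
x_k\in I,\qquad |\w_k-\delta_kx_ke|\le\eps_k\delta_k .
\]
By Lemma \ref{L:read}, \eqref{poly} and \eqref{sine}, outside an event of probability $C\eps_k$ the output of $\mathsf D_k$ is
\[
\delta_k\bigl(\pm2\sin\omega(x_k+\gamma_k)\,e+O(\eps_k)\bigr),
\]
where the sign is deterministic. The variable $\gamma_k$ is independent of the past at $t_k$ and has variance at least $1$. So for any fixed large $C_1$, we have $|\sin\omega(x_k+\gamma_k)|\ge C_1\eps_k$ outside an event of probability $C\eps_k$. Lemmas \ref{L:entry}(ii) and \ref{L:hold}(ii) then give
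\[
s_{k-1}=\pm\sign\sin\omega(x_k+\gamma_k),\qquad \operatorname{dist}\bigl(x_{k-1},\{x_+,x_-\}\bigr)\le\eps_{k-1}.
\]
The second conclusion, for stage $k+1$, lets us replace $x_k$ in the first by $x_+$ or $x_-$ according to $s_k$. Since $\omega(x_+-x_-)=\pi$, we obtain
\begin{equation}\label{rec}
\mathbb P(s_{k-1}\ne s_k\xi_k)\le C2^{-k},\qquad \xi_k:=\pm\sign\sin\omega(x_++\gamma_k).
\end{equation}
The density of $\gamma_k$ is unimodal and at most $(2\pi)^{-1/2}$, and $\sign\sin\omega y$ changes sign under a shift by $5/6$. Hence $|\E\xi_k|\le\frac56(2\pi)^{-1/2}<\frac12$.

\emph{Step 4: conclusion.} Let $k<n<N$, and let $\mathcal G_n$ be generated by the increments of $W$ after $t_n$. By \eqref{rec}, $s_k=s_N\xi_N\cdots\xi_{k+1}$ outside an event of probability $C2^{-k}$. The variables $s_N,\xi_N,\dots,\xi_{n+1}$ are independent of each other and of $\mathcal G_n$. The remaining factors are $\mathcal G_n$-measurable. Therefore
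\[
\E\bigl|\E(s_k\mid\mathcal G_n)\bigr|\le C2^{-k}+2^{-(N-n)}.
\]
Let $N\to\infty$, and then $n\to\infty$. The $\sigma$-fields $\mathcal G_n$ increase to $\sigma(W)$, so \eqref{indep} follows. For a strong solution the left side of \eqref{indep} would equal $1$. \qed

\appendix
\section{Linear gates}

Let $X_1$ be the space of fields $v=\LP\dv\Sigma\in X$ with $\Sigma\in L^1$ symmetric, normed by $|v|+\inf\|\Sigma\|_{L^1}$. Let $M(v)=(\int\Sigma)^\circ$, where $^\circ$ denotes the traceless part. If $\LP(\xi)$ is the symbol of $\LP$, then
\begin{equation}\label{low}
\hat v(\xi)=i\LP(\xi)M(v)\xi+o(|\xi|),
\end{equation}
so $M(v)$ is well defined. Let $\Gamma_t$ be the heat kernel, and put $\dip(M)=\LP\dv(M\Gamma_1)$. Dominated convergence in Fourier variables gives
\begin{equation}\label{dip}
\Lambda^3g_\Lambda e^{\Lambda^2\Delta}v\to\dip(M(v))\quad\text{in }X,\qquad v\in X_1 .
\end{equation}
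Let $X^1$ be the space of fields $\phi=\LP\varphi$ with $\varphi\in L^1\cap L^2$. The vector $\bar\phi=\int\varphi$ is well defined in the same way.

By Duhamel's formula, $\kc$ maps $X$ boundedly into $X_1$, with $(1+|x|)\Sigma\in L^1$. Likewise $\kc^*$ maps $X$ boundedly into $X^1$. The operator $S$ multiplies $\|\Sigma\|_{L^1}$ by at most $\Lambda^{-3}$, and $S^*$ multiplies $\|\varphi\|_{L^1}$ by at most $\Lambda$.

\begin{lemma}\label{L:couple}
\begin{description}
\item[(a)] If $v,\phi\in X$ are non-zero, then $(\phi,gv)\ne0$ for some similarity $g$.
\item[(b)] If $0\ne v\in X_1$, then $M(Lv)\ne0$ for some control. If $0\ne\phi\in X^1$, then $\overline{L^*\phi}\ne0$ for some control.
\item[(c)] Let a gate have ratio $\Lambda>1$. Generalised eigenvectors of $L$ with eigenvalue of modulus greater than $1$ lie in $X_1$, with $(1+|x|)\Sigma\in L^1$. Those of $L^*$ with eigenvalue of modulus greater than $\Lambda$ lie in $X^1$.
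\end{description}
\end{lemma}

\begin{proof}
(a) Integrate $|(\phi,gv)|^2$ over the centre and over $R\in O(3)$, using Plancherel's theorem. The result is a positive multiple of $\int|\hat\phi(\xi)|^2m(|\xi|/\Lambda)\,d\xi$, where $m(r)$ is the mean of $|\hat v|^2$ on the sphere of radius $r$. This is positive for some $\Lambda$.

(b) For the control with field $sh$, the derivative of $M(Lv)$ at $s=0$ is $-\iint(h\otimes v+v\otimes h)^\circ$, where $v$ evolves by the heat flow. Suppose it vanishes for all $h$. Then $\xi\times N\hat v(\xi)=0$ for all traceless symmetric $N$, so $v=0$. Similarly, the $i$-th component of $\overline{L^*\phi}$ has derivative $\iint h\cdot\partial_i\phi$, where $\phi$ evolves by the backward heat flow. This cannot vanish for all $h$.

(c) On the corresponding finite-dimensional spectral subspace, $v=\sum_{j\ge0}S^j\kc L^{-j-1}v$. The bounds above show that the series converges in $X_1$. The first moment of $\Sigma$ also converges, since it is multiplied by at most $C(1+j)\Lambda^{-3j}$ under $S^j$. The adjoint series converges in $X^1$ under the stated condition.
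\end{proof}

We use the following result of Albritton, Bru\'e and Colombo \cite[Theorem 3.1, Corollary 3.2]{ABC}; see also \cite[Section 2.1]{ABC2}. \emph{There is a divergence-free $\bar U\in C_c^\infty(\R^3)$ such that the operator
\[
v\mapsto\Delta v+\tfrac12(1+x\cdot\nabla)v-\LP(\bar U\cdot\nabla v+v\cdot\nabla\bar U)
\]
in the complexification of $X$ has an eigenvalue $\lambda_*$ whose real part is as large as we wish.} We take $\operatorname{Re}\lambda_*>1$.

\begin{proof}[Proof of Proposition \ref{P:lin}]
Let $\mathfrak P$ be the norm closure of the positive multiples of linear parts of gates. It is a semigroup, stable under composition with similarities.

\emph{Step 1: finite rank.} Take $a=(1+t)^{-1/2}\bar U(x/\sqrt{1+t})$, $T=3$ and $g=g_2$. The resulting operator has the eigenvalue $4^{\lambda_*}$. Cutting $a$ off near $t=0$ and $t=3$ gives a gate whose linear part $J_+$ has spectral radius greater than $4$.

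Now replace $a$ by $sa$, $0\le s\le1$. Outside the disc of radius $2^{-1/2}$, the spectrum consists of isolated eigenvalues of finite multiplicity. So the spectral radius is continuous in $s$ where it exceeds $2^{-1/2}$. It is upper semicontinuous everywhere and at most $2^{-1/2}$ at $s=0$. Hence some $s$ gives an operator $J_-$ with spectral radius in $(2^{-1/2},1)$.

Along subsequences, $J_\pm^n/\|J_\pm^n\|$ converges in norm to a non-zero finite-rank operator $\Xi_\pm\in\mathfrak P$. By Lemma \ref{L:couple}(c), $\Xi_+$ has range in $X_1$ and $\Xi_+^*$ has range in $X^1$.

\emph{Step 2: rank one.} By Lemma \ref{L:couple}(b) and \eqref{dip}, $\mathfrak P$ contains an operator
\[
v\mapsto\dip(M_0v),
\]
where $M_0$ is a non-zero linear map into the traceless symmetric matrices. By the same lemma it contains $\Xi'=\sum v_i\phi_i^*$, with $v_i$ independent, $\phi_i\in X^1$, and some $\bar\phi_i\ne0$. Put $\Upsilon c=\sum(\bar\phi_i\cdot c)v_i$ for $c\in\R^3$. If $g$ has centre $y$, rotation $R$ and ratio $r\to0$, then $r^{-1}\Xi'ge^{\Delta}$ converges in norm to
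\[
v\mapsto\Upsilon R^T(e^\Delta v)(y).
\]
So this operator is in $\mathfrak P$ too.

Since $(-\Delta)^{-1}\Gamma_1=\int_1^\infty\Gamma_t\,dt$, direct differentiation gives
\[
\dip(M)(x)=\frac12\Bigl(\int_1^\infty\frac{\Gamma_t(x)}{t^2}\,dt-\Gamma_1(x)\Bigr)Mx-\frac18\Bigl(\int_1^\infty\frac{\Gamma_t(x)}{t^3}\,dt\Bigr)(x\cdot Mx)\,x .
\]
The first bracket is radial, negative at $0$, and positive for large $|x|$. So it vanishes on a sphere. The field $e^\Delta\dip(M)$ is a multiple of a dilate of $\dip(M)$. Hence for $y$ on a suitable sphere, the product of our two operators is a non-zero multiple of
\[
v\mapsto\bigl(y\cdot(M_0v)y\bigr)\,\Upsilon R^Ty .
\]
Choose $y$ and then $R$ so that this is non-zero. It has rank one. By Lemma \ref{L:couple}(a), we can compose it with a similarity so that its trace is non-zero. Its square is then a positive multiple of a rank-one projection $\Pi_0$, and $\Pi_0\in\mathfrak P$.

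\emph{Step 3: the gain.} For each sign, Lemma \ref{L:couple}(a) gives similarities $g,g'$ with $\Pi_0g\,\Xi_\pm g'\Pi_0=c\,\Pi_0$ and $c\ne0$. Fix a gate whose linear part $L$ has $L/\kappa$ close to $\Pi_0$, for some $\kappa>0$. Let $\sA_\pm$ be the gate with linear part $(LgJ_\pm^ng'L)^2$, where $n$ is large and in the subsequence of Step 1. This operator is within a relative error $\alpha$ of $\kappa_\pm\Pi_0$, where
\[
\kappa_\pm=(c\kappa^2\|J_\pm^n\|)^2 .
\]
Its ratio is a constant times $4^n$. As $n\to\infty$, we have $\kappa_-\to0$ and $\kappa_+/16^n\to\infty$.
\end{proof}

\section{Polynomial gates}

Here $L$ is the linear part of $\sA$. The fields $e$ and $\psi$ lie in all Sobolev spaces. For a gate and a smooth $v$, let $Q(v)$ be the output of the linear equation with zero initial value and right side $-B(U(t)v)$. Thus $(\chi,Q(v))$ is the integral in \eqref{dual0} with $w=Uv$. Without a subscript, $Q$ refers to $\sA$. Put
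\[
e_2=\sum_{i\ge1}\mu^{-2i}L^{i-1}Q(e).
\]
The series converges in $X_1$, because $L^i=S^i+\sum_{j<i}S^j\kc L^{i-1-j}$ has norm $O(\mu^i)$ there. For a gate $\mathsf N$ with $(\psi,L_{\mathsf N}e)=0$, define
\begin{equation}\label{q}
q=\bigl(\psi,L_{\mathsf N}e_2+Q_{\mathsf N}(e)\bigr)+\sum_{i\ge0}\mu^{-i-1}\bigl(\psi,Q(L^iL_{\mathsf N}e)\bigr).
\end{equation}
This is the sum of the integrals in \eqref{dual0} over $\cdots\sA\sA\,\mathsf N\,\sA\sA\cdots$, for the linear solution that enters $\mathsf N$ as $e$ and the adjoint solution that ends $\mathsf N$ as $\psi$.

\begin{lemma}\label{L:fold}
There is a family $\mathsf N_s=(T,a_0+sa_1,g)$ of ratio at least $2$ such that $\beta(s)=(\psi,L_{\mathsf N_s}e)$ satisfies $\beta(0)=0$ and $\beta'(0)\ne0$, and such that $q\ne0$ for $\mathsf N_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a limit problem.} By Lemma \ref{L:couple}(b), there is a control $\mathsf c$ such that $v=L_{\mathsf c}e$ has $M_1:=M(v)\ne0$. Put $v_2=L_{\mathsf c}e_2+Q_{\mathsf c}(e)$.

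For a similarity $g$, write $(\psi,g\dip(M))=N:M$ with $N$ traceless and symmetric. By Lemma \ref{L:couple}(a) we can make $N\ne0$. Composing $g$ with rotations replaces $N$ by its conjugates, whose average over the connected group $SO(3)$ is zero. So we can also arrange $N:M_1=0$.

Let $\mathsf N$ consist of $\mathsf c$, then a control with field $h$ and duration $1$, and then the passive gate $(\Lambda^2,0,gg_\Lambda)$. Let $v^h(t)$, $t\ge0$, solve \eqref{lin} with field $h$ and initial value $v$. Let $v_2^h$ solve the same equation with right side $-B(v^h)$ and initial value $v_2$. As $\Lambda\to\infty$,
\begin{align*}
\Lambda^3(\psi,L_{\mathsf N}e)&\to\beta_\infty(h):=-2\iint Nh\cdot v^h,\\
\Lambda^3\bigl(\psi,L_{\mathsf N}e_2+Q_{\mathsf N}(e)\bigr)&\to q_\infty(h):=N:M(v_2)-\iint\bigl(2Nh\cdot v_2^h+Nv^h\cdot v^h\bigr),
\end{align*}
with integrals over $(0,\infty)\times\R^3$. Indeed, let $\phi$ be the adjoint solution in the passive gate. Then $\Lambda^3\nabla\phi$ is bounded, and it tends pointwise to a constant matrix with symmetric part $-N$. Also $|v^h(t)|^2=O(t^{-5/2})$, so dominated convergence applies. Both limits are locally uniform on finite-dimensional spaces of fields $h$, and the first holds in $C^1$. The series in \eqref{q} is $O(|L_{\mathsf N}e|^2)=O(\Lambda^{-6})$.

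It therefore suffices to find $h$ with
\begin{equation}\label{goal}
\beta_\infty(h)=0,\qquad \beta_\infty'(h)\ne0,\qquad q_\infty(h)\ne0 .
\end{equation}
For large $\Lambda$ we can then move $h$ slightly along a transversal line to make $(\psi,L_{\mathsf N}e)$ vanish, and use that line as the family.

\emph{Step 2: first variations.} Write $v(t)$ and $v_2(t)$ for the solutions with $h=0$. Then $\beta_\infty(0)=0$, and Duhamel's formula gives
\[
\beta_\infty'(0)h=-2\iint h\cdot Nv,\qquad q_\infty'(0)h=-2\iint h\cdot(Nv_2+\Theta).
\]
Here $\Theta=(\nabla\chi+\nabla\chi^T)v$, where $\hat\chi(t)=\LP(\xi)N\hat v(t)/(2|\xi|^2)$. For $t>0$ we have $\nabla\chi(t)\in L^2$. By Lemma \ref{L:couple}(c), $\hat v(t)\in H^1$. Hence $(1+|x|)\Theta(t)\in L^1$.

We use the following fact.
\begin{quote}
$(*)$ If $v'\in X_1$, $(1+|x|)\Theta'\in L^1$, and $Nv'+\Theta'$ is curl-free, then $M(v')=0$.
\end{quote}
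To prove it, put $M=M(v')$ and expand $\xi\times(N\hat v'+\hat\Theta')=0$ at $\xi=0$. By \eqref{low} and $\hat\Theta'\in C^1$, the function $\xi\times N\LP(\xi)M\xi$ is a polynomial. So the irreducible polynomial $|\xi|^2$ divides $(\xi\cdot M\xi)(\xi\times N\xi)$. If $\xi\times N\xi=|\xi|^2c$, the scalar product with $\xi$ gives $c=0$. Then $N$ is scalar and hence zero, which is false. So $|\xi|^2$ divides $\xi\cdot M\xi$, and $M=0$.

Since $M_1\ne0$, $(*)$ gives $\beta_\infty'(0)\ne0$. Suppose \eqref{goal} has no solution. The implicit function theorem then gives $q_\infty'(0)=c\,\beta_\infty'(0)$ for some $c$. Thus $N(v_2-cv)+\Theta$ is curl-free for $0<t<1$. By $(*)$, $M(v_2(t))=cM_1$ is constant there. Its derivative is $-(\int v\otimes v\,dx)^\circ$. By analyticity, this matrix vanishes for all $t>0$.

Let $t\to\infty$ and use \eqref{dip}. We find that $\int\dip(M_1)\otimes\dip(M_1)$ is a scalar matrix. By Plancherel's theorem it is a positive multiple of the spherical mean of $\LP(\xi)M_1\xi\otimes\LP(\xi)M_1\xi$, which equals
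\[
\tfrac17M_1^2+\tfrac2{105}|M_1|^2I .
\]
But the square of a non-zero traceless symmetric $3\times3$ matrix is never scalar. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:poly}]
Changing the signs of $e$ and $\psi$ changes the sign of $q$, so we may assume $q>0$. Put $\delta^{(n)}=\mu^{-3n}/q$.

\emph{Step 1: bounds.} Let $p(x)=bx+x^2$. Choose $s_n\to0$ with $\beta(s_n)=b\mu^{-2n}$, and consider the gate
\[
\sA^n\,\mathsf N_{s_n}\,\sA^n .
\]
Take a free trajectory with $0<r:=|\w|\le K\delta^{(n)}$. Let $\w_0,\dots,\w_{2n+1}$ be its successive states, and put $x_j=(\psi,\w_j)$. By \eqref{dual0}, Lemma \ref{L:lin} and \eqref{A}, each factor $\sA$ with small input satisfies
\begin{equation}\label{step}
|x_{j+1}-\mu x_j|\le C|\w_j|^2,\qquad |\w_{j+1}-x_{j+1}e|\le\sigma|\w_j| .
\end{equation}
Induction gives
\[
|\w_j|\le Cr\mu^j,\qquad x_j=\mu^j\bigl(x_0+O(r^2\mu^j)\bigr)\qquad(j\le n).
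\]
In particular $|\w_{n+1}|\le Cr\mu^n$.

Pull $\psi$ back through $\mathsf N_{s_n}$ and $i$ copies of $\sA$. The result is $b\mu^{i-2n}\psi+O(\sigma^i)$ in $H^1$. Summing \eqref{dual0} gives
\begin{equation}\label{mid}
x_{n+1}=b\mu^{-n}x_0+O(\sigma^nr)+\sum_{i=0}^nI_{-i},\qquad |I_{-i}|\le Cr^2\mu^{2n-i}.
\end{equation}
Here $I_{-i}$ is the quadratic integral in the factor $i$ places before $\mathsf N_{s_n}$. Since $r\le C\mu^{-3n}$, we get $|x_{n+1}|\le Cr\mu^{-n}$.

A second induction gives
\begin{equation}\label{after}
|\w_{n+1+i}|\le C_1r\mu^{n-2i}+C_2r\mu^{i-n},\qquad 0\le i\le n .
\end{equation}
Indeed, if \eqref{after} holds before the index $i$, then \eqref{step} yields
\[
\mu^{-i}|x_{n+1+i}|\le Cr\mu^{-n}\bigl(1+C_1^2+rC_2^2\bigr).
\]
As $\sigma=\mu^{-2}/2$, the induction closes if we choose $C_1$, then $C_2$, and then $n$ large. Thus
\begin{equation}\label{end}
x_{2n+1}=\mu^n\Bigl(x_{n+1}+\sum_{i=1}^nI_i\Bigr),\qquad |I_i|\le Cr^2\bigl(\mu^{2n-5i}+\mu^{i-2n}\bigr),
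\end{equation}
where $I_i$ is the quadratic integral in the $i$-th factor after $\mathsf N_{s_n}$, tested with $\mu^{-i}\psi$.

\emph{Step 2: the limit.} Take any sequence of such trajectories with $n\to\infty$. Passing to a subsequence, let $x_0/r\to\bar x$. Apply Lemma \ref{L:lin} to the single gate $\sA^j$, with $j$ fixed. For large $n$, across any $j$ consecutive factors $\sA$, it gives
\[
|\w_l-x_le|\le C\sigma^j|\w_{l-j}| .
\]
Since $j$ is arbitrary, the bounds of Step 1 imply
\[
\frac{\w_{n-i}}{r\mu^n}\to\mu^{-i}\bar xe\quad\text{for each fixed }i,\qquad |\w_{2n+1}-x_{2n+1}e|=o(r).
\]
By Lemma \ref{L:comp}, in each factor at a fixed distance from $\mathsf N_{s_n}$, the trajectory divided by $r\mu^n$ converges to $\bar x$ times the linear solution used in \eqref{q}. The quadratic integrals converge too. The variation $s_na_1$ of the field is treated here as the term $z$. The bounds in \eqref{mid} and \eqref{end} allow summation, so
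\[
(r\mu^n)^{-2}\sum_{|i|\le n}I_i\to q\bar x^2 .
\]
Since $\mu\sigma<1$ and $r\mu^{3n}$ is bounded, we conclude that
\[
\bigl|\w^+-(bx_0+q\mu^{3n}x_0^2)e\bigr|=o(r),
\]
uniformly as $n\to\infty$. This is \eqref{poly} for free trajectories; the case $r=0$ is trivial by \eqref{bound}.

For free linear trajectories, $|\w^+-bx_0e|=o(r)$. This holds because $L^nL_{\mathsf N_{s_n}}L^n=b\Pi+O(\mu^n\sigma^n)$ and the ratio tends to infinity.

For $p\in\mathcal P_N$, compose $N$ such gates with the same $n$, using a larger $K$ and a smaller $\eps$. Each factor of $p$ is locally Lipschitz and fixes $0$. So we obtain \eqref{poly}, with $\eps/2$, for free trajectories, and its linearisation at $0$ for free linear trajectories.

\emph{Step 3: general trajectories.} Fix this gate. Suppose \eqref{poly} fails along a sequence with $\vk\to0$ and $C\to\infty$. By \eqref{bound}, $\nu=o(|\w|)$. Divide the trajectories by $|\w|$, pass to a subsequence with $|\w|\to\lambda\in[0,K\delta]$, and apply Lemma \ref{L:comp}. If $\lambda>0$, the limit multiplied by $\lambda$ is a free trajectory contradicting Step 2. If $\lambda=0$, the limit is a free linear trajectory contradicting Step 2.
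\end{proof}

\end{document}
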